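\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\db{\overline\partial}
\def\re{\operatorname{Re}}
\def\K{\mathcal K}
\def\n#1{\Vert #1\Vert}

\title[The $\db$-equation on convex domains]
{Optimal Lipschitz and uniform estimates for the $\db$ equation on non-smooth convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32W05, 32A26}
\keywords{The $\db$-equation, convex domain, optimal Lipschitz estimate, uniform estimate, Berndtsson--Andersson formula.}

\begin{document}

\begin{abstract}
We find the optimal Lipschitz and $L^r$ estimates for $\db u=f$ with $L^p$ data on the singular convex domains studied by Nguy\^en and Youssfi, and we remove the logarithm which they conjectured to be necessary. This follows from a necessary and sufficient geometric condition, valid on every bounded convex domain of $\C^2$ and on convex domains of uniform finite type in $\C^n$, with no regularity of the boundary. We also prove that uniform estimates hold on every bounded convex domain of $\C^2$, and fail on some smooth convex domain of $\C^n$ for each $n\ge3$.
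\end{abstract}

\maketitle

\noindent 1. Introduction and statement of the main results\\
2. The norms attached to a convex domain\\
3. Integral formulas on convex domains\\
4. Integral estimates\\
5. Lipschitz and $L^r$ estimates\\
6. Uniform estimates in $\C^2$\\
7. Lower bounds for solutions\\
8. Proof of the main results

\section{Introduction and statement of the main results}

Let $N=(n_1,\dots,n_m)$ be an $m$-tuple of positive integers with sum $n\ge2$. Our starting point is the convex domain
\begin{equation}
\Omega_N:=\Big\{Z\in\C^{n_1}\times\dots\times\C^{n_m}:\ \sum_{j=1}^m\big(|Z_j|^2+|Z_j\bullet Z_j|\big)<1\Big\},
\end{equation}
where $z\bullet w:=\sum z_iw_i$. This family contains a Euclidean ball and the minimal ball. The boundary is singular as soon as some $n_j$ exceeds $1$.

For smooth boundaries, optimal estimates for $\db$ are known on strongly pseudoconvex domains \cite{Kr}, on complex ellipsoids \cite{CKM} and on convex domains of finite type \cite{Cu,DFF,Fi,He,Ya}. Nguy\^en and Youssfi treated $(0,1)$-forms on the minimal ball \cite{NY1} and then on $\Omega_N$ \cite{NY2}. They obtained Lipschitz solutions for $L^p$ data with $p$ large, and the modulus of continuity $h^{1/2}|\log h|$ for bounded data. They conjectured that the logarithm cannot be removed, and asked for the optimal $(L^p,L^r)$ estimates.

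Less is known without a finite type assumption. On smooth convex domains of $\C^2$ there are the $L^p$ estimates of Polking \cite{Po} and the BMO estimate of Range \cite{Ra}. Bounded solutions were found on special domains of infinite type \cite{FLZ,Kh}, and Forn\ae ss and Kim \cite[Problem 3]{FK} asked about all convex domains of $\C^2$ with $\mathcal C^1$ boundary. Bounded solutions need not exist on smooth pseudoconvex domains (Sibony \cite{Si}, Berndtsson \cite{Be}), even when the boundary is real analytic (Du \cite{Du}). To our knowledge no convex example was known.

We write $\Lambda_\alpha$, $0<\alpha<1$, for the space of bounded functions satisfying a Lipschitz condition of order $\alpha$. Forms are measured coefficientwise, and \emph{closed} means $\db$-closed in the sense of distributions. The equation is \emph{solvable from $X$ to $Y$} in degree $q$ if every closed $(0,q)$-form $f$ with coefficients in $X$ equals $\db u$ for some $u$ with coefficients in $Y$. By the open mapping theorem one can then choose $u$ with $\n u_Y\le C\n f_X$. We always take $1\le q\le n-1$.

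Our first result concerns $\Omega_N$.

\begin{thm}\label{A}
Let $k$ be the number of indices $j$ with $n_j\ge2$, and put
$$d:=n+1+\min(k,\,n-q-1).$$
There is a linear operator $T$ such that $\db Tf=f$ for every closed $(0,q)$-form $f$ with coefficients in $L^1(\Omega_N)$, and
$$\begin{array}{lll}
\n{Tf}_{\Lambda_\alpha}\le C\n f_{L^p},&\alpha=\frac12-\frac dp,&\text{if } 2d<p\le\infty;\\[3pt]
\n{Tf}_{L^r}\le C\n f_{L^p},&\frac1r=\frac1p-\frac1{2d},&\text{if } 1\le p<2d.
\end{array}$$
For any larger $\alpha$ or $r$, the equation is not solvable from $L^p$ to $\Lambda_\alpha$ or $L^r$.
\end{thm}

Bounded data thus have solutions in $\Lambda_{1/2}$, and the conjecture of \cite{NY2} is false. For $q=1$ and $p<\infty$ our exponent $\alpha$ agrees with \cite[Theorem 1.1]{NY2}, except when $N=(2,\dots,2)$ and $m\ge2$. The value $\frac12-\frac{3m}p$ stated there for this case is too large, and the correct one is $\frac12-\frac{3m+1}p$. A direct check is given at the end of the paper.

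Now let $\Omega$ be any bounded convex domain of $\C^n$. For $z\in\Omega$, let $\tau_j(z)$ be the radius of the largest Euclidean ball of complex dimension $j$ centered at $z$ and contained in $\Omega$. Then $\tau_1\ge\dots\ge\tau_n=\delta$, the distance to $\partial\Omega$. Put
$$W_q:=\tau_q^{2q}\,\tau_{q+1}^2\cdots\tau_n^2,\qquad \gamma_\theta:=\tau_q\,W_q^{-\theta}\quad(\theta\ge0).$$
Let $\Omega_t$ be the open $t$-neighborhood of $\Omega$, with $\Omega_0=\Omega$. For $z\in\Omega_t$, let $1/\n v_{z,t}$ be the radius of the largest disc $\{|\lambda|<r\}$ on which $z+\lambda v\in\Omega_t$. We call $\Omega$ of \emph{uniform finite type} if, for some $C>0$ and $0<\varepsilon\le1$,
\begin{equation}\label{U}
\n v_{\xi,\lambda t}\le C\lambda^{-\varepsilon}\n v_{\xi,t}\qquad(\xi\in\partial\Omega,\ v\in\C^n,\ 0<t\le\lambda t\le1).
\end{equation}
Smooth convex domains of finite type have this property \cite{Mc}, and we shall see that $\Omega_N$ has it. Wang and Zimmer \cite{WZ} use an expansion property of this kind to characterize Gromov hyperbolicity of the Kobayashi metric.

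\begin{thm}\label{B}
Let $\Omega\subset\C^n$ be a bounded convex domain. Assume that $n=2$, or that $\Omega$ is of uniform finite type. In degree $q$:

(i) for $1\le p\le\infty$ and $0<\alpha<1$, the equation is solvable from $L^p$ to $\Lambda_\alpha$ if and only if $\gamma_{1/p}\le C\delta^\alpha$ on $\Omega$;

(ii) for $1\le p<r<\infty$, it is solvable from $L^p$ to $L^r$ if and only if $\gamma_{1/p-1/r}$ is bounded on $\Omega$.

\noindent One linear operator gives all these solutions. The conditions are necessary on every bounded convex domain.
\end{thm}

In dimension two we also reach the limiting case $p=\infty$, $\alpha=0$. This answers the question of Forn\ae ss and Kim.

\begin{thm}\label{C}
On every bounded convex domain $\Omega\subset\C^2$ there is a linear operator $T$ such that $\db Tf=f$ and $\n{Tf}_{L^\infty}\le C\n f_{L^\infty}$ for all bounded closed $(0,1)$-forms $f$.
\end{thm}

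Neither theorem extends to all convex domains in higher dimension.

\begin{thm}\label{D}
Let $n\ge3$, $q=1$, and write $z=(z',z_n)$.

(i) The convex domain $\{|z|^2+|\re z'|<1\}$ satisfies $\tau_1\le C\delta^{1/2}$. Nevertheless the equation is not solvable there from $L^\infty$ to $\Lambda_\alpha$ when $\alpha>\frac{6-n}8$, in particular when $\alpha=\frac12$. If $n\ge7$, it is not solvable from $L^\infty$ to $L^\infty$.

(ii) There are a bounded convex domain $D\subset\C^n$, whose boundary is $\mathcal C^\infty$ and strongly convex outside one circle, and a closed $(0,1)$-form $f$, continuous on $\overline D$, such that $\db u=f$ has no bounded solution.
\end{thm}

The paper is arranged as follows. Section 2 contains the geometry, which goes back to the polydiscs of McNeal \cite{Mc} and the supporting half-spaces of Nikolov and Pflug \cite{NP}. In Section 3 we insert a weight built from these half-spaces into the formula of Berndtsson and Andersson \cite{BA}. Cumenge \cite{Cu} used the Bergman kernel for a similar purpose on smooth domains. The kernel is estimated in Section 4, and the sufficiency part of Theorem \ref B follows in Section 5. In Section 6 we construct a second kernel in $\C^2$ and subtract an exact form from it. As in Henkin's treatment of the bidisc \cite{Hn}, the estimate then uses $\db f=0$. Section 7 contains the test forms, and Section 8 completes the proofs.

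We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the domain and the exponents, and $A\approx B$ if also $B\lesssim A$.

\section{The norms attached to a convex domain}

Let $\mathcal L$ be the set of complex affine functions $\ell$ with $\re\ell>0$ on $\Omega$ whose linear part $\ell'$ has norm $1$. The function $\varrho:=\inf_{\mathcal L}\re\ell$ is concave and $1$-Lipschitz on $\C^n$. It equals $\delta$ on $\Omega$, and $\Omega_t=\{\varrho>-t\}$. Hence
\begin{equation}\label{norm}
\n v_{z,t}=\sup_{\ell\in\mathcal L}\frac{|\ell'(v)|}{\re\ell(z)+t}.
\end{equation}
Put $\n v_z:=\n v_{z,0}$ and $R(\zeta,z):=1+\n{z-\zeta}_\zeta$. From \eqref{norm} we read off, for $z,\zeta\in\Omega$,
\begin{gather}
\n v_\zeta\le R(\zeta,z)\n v_z,\qquad \delta(z)\le R(\zeta,z)\delta(\zeta),\label{one}\\
\n v_{z,t}\le\n v_z\le(1+t/\delta(z))\n v_{z,t}.\label{two}
\end{gather}
Moreover, for $z,\zeta\in\overline\Omega$,
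\begin{equation}\label{three}
\n\cdot_{z,t}\approx\n\cdot_{\zeta,t}\quad\text{if }\ \n{z-\zeta}_{\zeta,t}\le\tfrac12\ \text{ or }\ |z-\zeta|\lesssim t.
\end{equation}
Let $P(z)$ be the unit ball of $\n\cdot_z$. By John's ellipsoid theorem and the min-max principle, there are unitary coordinates, said to be \emph{adapted} to $z$, in which $\n v_z\approx\max_j|v_j|/\tau_j(z)$.

Choose a maximal family of points $a_\nu$ whose \emph{cores} $a_\nu+\frac1{100}P(a_\nu)$ are disjoint. By \eqref{norm}, the sets $a_\nu+\frac1{10}P(a_\nu)$ cover $\Omega$, and the sets $P_\nu:=a_\nu+\frac12P(a_\nu)$ have bounded overlap. So there is a partition of unity $\chi_\nu\in\mathcal C_0^\infty(P_\nu)$ with $|d\chi_\nu(v)|\lesssim\n v_{a_\nu}$. These constants depend only on $n$. For $\zeta\in P_\nu$ we have $\tau_j(\zeta)\approx\tau_j(a_\nu)$ and $R(\zeta,z)\approx R_\nu(z):=R(a_\nu,z)$.

When $n=2$ we write $\tau:=\tau_1$. If $L$ is a linear form with $|L|\approx1$ and $|Lv|\lesssim\delta(z)\n v_z$ for all $v$, then
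\begin{equation}\label{four}
\n v_z\approx|Lv|/\delta(z)+|v|/\tau(z).
\end{equation}
This is clear if $\delta\approx\tau$. In adapted coordinates $|L_1|\lesssim\delta/\tau$. So if $\delta/\tau$ is small, then $|L_2|\approx1$ and $|v_2|\lesssim|Lv|+|v_1|\delta/\tau$, which gives \eqref{four}.

The next lemma is the reason why dimension two is special.

\begin{lem}\label{chain}
Let $n=2$. There is a constant $0<c_0\le\frac1{40}$ such that, for $z\in\Omega$, $\sigma>0$ and $R\ge1$, the set
$$\{\zeta\in\Omega:\ \sigma\le\tau(\zeta)<2\sigma,\ R(\zeta,z)\le R\}$$
is a union of $O(R^7)$ Borel sets $A$ with the following property. Each $a\in A$ is the origin of unitary coordinates $(s,w)$ in which

(i) $\n{(s,0)}_a\le\frac12$ for $|s|\le20c_0\sigma$, and $\re w>-\delta(a)$ on $\Omega$;

(ii) each $b\in A$ satisfies $|s|\le c_0\sigma$ and $|w|\lesssim R\max(\delta(a),\delta(b))$.
\end{lem}

\begin{proof}
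Choose $\ell_\zeta\in\mathcal L$, Borel in $\zeta$, with $\ell_\zeta(\zeta)=\delta(\zeta)$. Put $L_\zeta:=\ell'_\zeta$ and let $e_\zeta$ be a unit vector in $\ker L_\zeta$. By \eqref{four}, $\n{e_\zeta}_\zeta\le1/(40c_0\sigma)$ on our set if $c_0$ is small. This gives (i), with $w=L_a(\zeta-a)$.

The set lies in the ball of center $z$ and radius $2R\sigma$. We can therefore split it into $O(R^4\cdot R^3)$ pieces on which $|a-b|\le c_0\sigma$ and $|L_a-L_b|\le c_0/R$. For $a,b$ in one piece, put $t:=\max(\delta(a),\delta(b))$ and $\omega:=|L_ae_b|=|L_be_a|$. Decomposing $z-b$ along $e_b$ and $e_b^\perp$, we get
$$|L_a(b-a)|\le|L_a(z-a)|+|L_b(z-b)|+\omega|z-b|\le2Rt+2R\sigma\omega.$$
Next we use \eqref{norm} at $b$, and decompose $b-a$ along $e_a$ and $e_a^\perp$:
\begin{align*}
40c_0\sigma\omega&\le\re\ell_a(b)+\re\ell_b(a)\le2t+|(L_a-L_b)(b-a)|\\
&\le2t+c_0\sigma\omega+\frac{c_0}R|L_a(b-a)|\le3t+3c_0\sigma\omega.
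\end{align*}
Hence $\sigma\omega\lesssim t$, and so $|L_a(b-a)|\lesssim Rt$.
\end{proof}

\begin{lem}\label{sum}
Assume that $n=2$ or that \eqref U holds. There is an integer $M_0$ with the following property. Let $0\le\theta<\frac1{2n}$, and let $I$ be a set of indices on which $\delta(a_\nu)$, or else $W_q(a_\nu)$, varies by a factor at most $2$. Then
$$\sum_{\nu\in I}R_\nu(z)^{-M_0}\gamma_\theta(a_\nu)\lesssim\sup_{\nu\in I}\gamma_\theta(a_\nu)\qquad(z\in\Omega).$$
\end{lem}

\begin{proof}
Suppose \eqref U holds. It extends to all $t>0$ and $\lambda\ge1$, since $\n v_{\xi,t}\approx|v|/t$ for $t\ge1$. Taking for $\xi$ a boundary point nearest to $a$, we deduce from \eqref{two} and \eqref{three} that
$$\n v_{a,t}\lesssim(\delta(a)/t)^\varepsilon\n v_a\qquad(t\ge\delta(a)).$$
Let $a,b$ be two of the points $a_\nu$ with $\nu\in I$ and $R_\nu(z)\le R$, and let $\lambda:=\delta(b)/\delta(a)\ge1$. For $t=CR^{1/\varepsilon}\delta(b)$ with $C$ large, both $\n{z-a}_{a,t}$ and $\n{z-b}_{b,t}$ are at most $\frac12$. Hence $\n\cdot_{a,t}\approx\n\cdot_{b,t}$, and with \eqref{two} we obtain
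$$\lambda^\varepsilon R^{-1/\varepsilon}\n v_b\lesssim\n v_a\lesssim\lambda R^{1/\varepsilon}\n v_b.$$
Either $\lambda\le2$, or $W_q(a)\approx W_q(b)$ and the first inequality gives $\lambda^\varepsilon\lesssim R^{1/\varepsilon}$. So the norms at all these points agree up to a factor $O(R^C)$. Their cores are disjoint, so by comparing volumes there are $O(R^{C'})$ such points. Summation over dyadic $R$ gives the result.

Suppose $n=2$, so that $W_1=\tau^2\delta^2$. Consider the $\nu\in I$ with $\sigma\le\tau(a_\nu)<2\sigma$. For these, $\delta(a_\nu)$ is comparable to a single number $t$. By Lemma \ref{chain} and \eqref{norm}, the cores of those $a_\nu$ which belong to one set $A$ lie in a box $|s|\lesssim\sigma$, $|w|\lesssim Rt$. Each core has volume $\approx\sigma^2t^2$. Hence $O(R^9)$ of these indices satisfy $R_\nu(z)\le R$. Finally, on $I$ the quantity $\gamma_\theta$ is comparable to a fixed multiple of $\sigma^{1-2\theta}$ or of $\sigma$. The sum over dyadic $\sigma$ is therefore dominated by its largest term.
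\end{proof}

\section{Integral formulas on convex domains}

Let $Q=\sum Q_j(\zeta,z)\,d\zeta_j$ be continuous on $\Omega\times\Omega$, locally Lipschitz in $\zeta$ and holomorphic in $z$. We identify $(1,0)$-forms with linear forms and put
$$g:=1+\langle Q,z-\zeta\rangle,\qquad b:=\partial_\zeta|\zeta-z|^2/|\zeta-z|^2.$$
We use the weighted Koppelman formula of \cite{BA}. For each integer $M\ge n$ there are constants $\kappa_j$, depending only on $n$ and $M$, such that the kernel
\begin{equation}\label{K}
K:=\sum_{j=1}^n\kappa_j\,g^{M-n+j}\,b\wedge(\db b)^{j-1}\wedge(\db Q)^{n-j}
\end{equation}
satisfies
\begin{equation}\label{Kop}
f=\pm\db\int f\wedge K_{q-1}\pm\int\db f\wedge K_q
\end{equation}
for all smooth compactly supported $(0,q)$-forms $f$. In \eqref K the operator $\db$ acts on both variables, and $K_q$ is the part of bidegree $(0,q)$ in $z$. There is no projection term, since $q\ge1$ and $Q$ is holomorphic in $z$. The formula is stated in \cite{BA} for $\mathcal C^1$ weights. Regularization in $\zeta$ extends it to our $Q$, and to compactly supported $f$ with $f,\db f\in L^1$.

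\begin{prop}\label{solve}
Suppose that $|g|\lesssim R(\zeta,z)^{-1/2}$, $|\db Q|\lesssim\delta(\zeta)^{-3}$ and $M\ge7n+2$. Then $Tf:=\pm\int_\Omega f\wedge K_{q-1}$ satisfies $\db Tf=f$ for every closed $(0,q)$-form $f\in L^1(\Omega)$.
\end{prop}

\begin{proof}
By \eqref{one}, $K=O(\delta(\zeta))$ as $\zeta\to\partial\Omega$, locally uniformly in $z$. Apply \eqref{Kop} to $\psi_\epsilon f$, where $\psi_\epsilon\in\mathcal C_0^\infty(\Omega)$ equals $1$ on $\{\delta\ge\epsilon\}$ and $|\nabla\psi_\epsilon|\lesssim1/\delta$. The last term of \eqref{Kop} is locally $O(\int_{\delta<\epsilon}|f|)$, which tends to $0$.
\end{proof}

\begin{lem}\label{weight}
Every bounded convex domain carries a smooth $Q$ as above such that
\begin{gather*}
|g|\lesssim R(\zeta,z)^{-1},\qquad|\db_\zeta g(u)|\lesssim\n u_\zeta,\\
|\langle Q,v\rangle|\lesssim\n v_\zeta,\qquad|\langle\db_\zeta Q(u),v\rangle|\lesssim\n u_\zeta\n v_\zeta.
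\end{gather*}
A derivative in $z$ multiplies these bounds by $1/\delta(\zeta)$. The constants depend only on $n$.
\end{lem}

\begin{proof}
Fix $a\in\Omega$. Applying \eqref{norm} to a net in the unit sphere of $\n\cdot_a$, we find affine functions $\ell_1,\dots,\ell_J$, with $J=J(n)$, such that $\re\ell_j>0$ on $\Omega$, $\ell_j(a)=1$ and
$$\tfrac12\n v_a\le\max_j|\ell'_j(v)|\le\n v_a.$$
Put
\begin{equation}\label{ga}
g_a:=\prod_j\frac{1+\ell_j(\zeta)}{1+\ell_j(z)},\qquad
Q_a:=-\sum_j\frac{\ell_j'}{1+\ell_j(z)}\prod_{i<j}\frac{1+\ell_i(\zeta)}{1+\ell_i(z)}.
\end{equation}
By telescoping, $g_a=1+\langle Q_a,z-\zeta\rangle$. For $\zeta\in a+P(a)$ and $z\in\Omega$ we have $|1+\ell_j(\zeta)|\le3$ and $|1+\ell_j(z)|\ge\max(1,|\ell_j'(z-a)|)$. Hence $|g_a|\lesssim R(a,z)^{-1}$ and $|\langle Q_a,v\rangle|\lesssim\n v_a$. A derivative in $z$ costs $\max|\ell_j'|\le1/\delta(a)$. Now take $Q:=\sum\chi_\nu(\zeta)Q_{a_\nu}$, and note that $\db_\zeta$ falls only on the $\chi_\nu$.
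\end{proof}

\section{Integral estimates}

In Sections 4 and 5 we assume the hypothesis of Theorem \ref B, and $T$ is given by Proposition \ref{solve} with the weight of Lemma \ref{weight} and $M=M_0+7n+2$.

The differentials $d\bar z$ in \eqref K come only from $\db b$, so $K_{q-1}$ involves only the terms $j\ge q$. In adapted coordinates, the coefficient of $d\bar\zeta_i\wedge d\zeta_l$ in $\db Q$ is $O(\tau_i^{-1}\tau_l^{-1})$. Therefore
\begin{equation}\label{Kest}
|K_{q-1}|\lesssim\K,\qquad|\nabla_zK_{q-1}|\lesssim\big(|\zeta-z|^{-1}+\delta(\zeta)^{-1}\big)\K,
\end{equation}
where
$$\K(\zeta,z):=R(\zeta,z)^{n-M}\sum_{j=q}^n|\zeta-z|^{1-2j}\prod_{i>j}\tau_i(\zeta)^{-2}.$$
Let $\n\cdot_{(\theta)}$ denote the norm of $L^{1/(1-\theta)}$.

\begin{lem}\label{int}
Let $0\le\theta<\frac1{2n}$, let $I$ be as in Lemma \ref{sum}, and put $P_I:=\bigcup_{\nu\in I}P_\nu$. Then
$$\n{\K(\zeta,\cdot)}_{(\theta)}\lesssim\gamma_\theta(\zeta),\qquad
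\n{\mathbf 1_{P_I}R(\cdot,z)\K(\cdot,z)}_{(\theta)}\lesssim\sup_{\nu\in I}\gamma_\theta(a_\nu).$$
\end{lem}

\begin{proof}
Fix $a\in\Omega$ and put $F_j(v):=|v|^{1-2j}\prod_{i>j}\tau_i(a)^{-2}$. The set $P(a)\cap\{|v|\le x\tau_j\}$ has volume $\lesssim\prod_i\min(x\tau_j,\tau_i)^2$. This is at most $x^{2j}W_j$ for $x\le1$, and at most $x^{2j-2}W_j$ for $x\ge1$. Where $|v|\approx x\tau_j$ we have $F_j\approx x^{1-2j}\tau_j/W_j$. The norm of $F_j$ on this part of $P(a)$ is thus
$$\lesssim\tau_jW_j^{-\theta}\min(x^{1-2j\theta},x^{-1}).$$
We sum over dyadic $x$. Since $W_j/W_{j+1}=(\tau_j/\tau_{j+1})^{2j}$, the quantity $\tau_jW_j^{-\theta}$ decreases with $j$. So $\n{\mathbf 1_{P(a)}F_j}_{(\theta)}\lesssim\gamma_\theta(a)$ for $j\ge q$. By homogeneity of $F_j$,
$$\big\Vert(1+\n v_a)^{-2n-1}F_j(v)\big\Vert_{(\theta)}\lesssim\gamma_\theta(a),$$
the norm being taken over $\C^n$. With $a=\zeta$ this is the first estimate. With $a=a_\nu$ it shows that the norm of $R(\cdot,z)\K(\cdot,z)$ on $P_\nu$ is $\lesssim R_\nu(z)^{-M_0}\gamma_\theta(a_\nu)$, and Lemma \ref{sum} gives the second estimate.
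\end{proof}

\begin{lem}\label{range}
If $\gamma_\theta\lesssim\delta^\alpha$ with $\theta,\alpha\ge0$, then $\theta<\frac1{2n}$ and $\alpha<1-2n\theta$.
\end{lem}

\begin{proof}
Take a ball in $\Omega$ which touches $\partial\Omega$. Along the radius ending at the point of contact, $\delta\to0$ and $\tau_q\ge\tau_{n-1}\gtrsim\delta^{1/2}$. Also $\gamma_\theta\ge\tau_q^{1-(2n-2)\theta}\delta^{-2\theta}$. Boundedness of $\gamma_\theta$ forces $(2n-2)\theta<1$, and then $\gamma_\theta\gtrsim\delta^{1/2-(n+1)\theta}$ on this radius. Hence $0\le\alpha\le\frac12-(n+1)\theta<1-2n\theta$.
\end{proof}

\section{Lipschitz and $L^r$ estimates}

\begin{prop}\label{suff}
(i) If $0<\alpha<1$ and $\gamma_{1/p}\lesssim\delta^\alpha$, then $T$ is bounded from $L^p$ to $\Lambda_\alpha$.

(ii) If $1\le p<r<\infty$ and $\gamma_{1/p-1/r}\lesssim1$, then $T$ is bounded from $L^p$ to $L^r$.
\end{prop}

\begin{proof}
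(i) Put $\theta:=1/p$, so that $\n\cdot_{(\theta)}$ is the norm dual to that of $L^p$. By Lemma \ref{range} we may apply Lemma \ref{int} to the sets $I=\{\nu:t\le\delta(a_\nu)<2t\}$, with $t$ dyadic. Using also \eqref{one}, we get
\begin{equation}\label{grad}
\begin{split}
\n{\K(\cdot,z)}_{(\theta)}&\lesssim\sum_{t\lesssim1}t^\alpha\lesssim1,\\
\n{\K(\cdot,z)/\delta}_{(\theta)}&\lesssim\sum_tt^{\alpha-1}\min(1,t/\delta(z))\lesssim\delta(z)^{\alpha-1}.
\end{split}
\end{equation}
In particular $\n{Tf}_{L^\infty}\lesssim\n f_{L^p}$.

Let $h:=|z-z'|\le\delta(z)/4$. By \eqref{one}, $R(\zeta,z'')\approx R(\zeta,z)$ for $z''\in[z,z']$. Note also that $\K\lesssim|\zeta-z|^{1-2n}$ when $|\zeta-z|\le2\delta(\zeta)$. We use the first bound of \eqref{Kest} for $|\zeta-z|<2h$, and the second one with the mean value theorem elsewhere. This gives
$$|K_{q-1}(\zeta,z)-K_{q-1}(\zeta,z')|\lesssim\frac{h\K(\zeta,z)}{\delta(\zeta)}+\frac{h^\alpha}{|\zeta-z|^{2n-1+\alpha}}+\frac{h^\alpha}{|\zeta-z'|^{2n-1+\alpha}}.$$
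By \eqref{grad} and the inequality $\alpha<1-2n\theta$, the right side has norm $\lesssim h^\alpha$. Hence
\begin{equation}\label{loc}
|Tf(z)-Tf(z')|\lesssim|z-z'|^\alpha\n f_{L^p}\qquad\text{if }|z-z'|\le\delta(z)/4.
\end{equation}

To remove this restriction, assume $0\in\Omega$, so that $\delta((1-t)z)\ge t\delta(0)$. Let $h=|z-z'|$ be small and put $t_0:=4h/\delta(0)$. Then \eqref{loc} applies to the pair $(1-t_0)z$, $(1-t_0)z'$. A bounded number of applications of \eqref{loc} shows that $Tf$ varies by $O(t^\alpha\n f_{L^p})$ between $(1-t)z$ and $(1-t/2)z$. Summing over $t=2^{-j}t_0$, for $z$ and for $z'$, proves (i).

(ii) Put $\theta:=\frac1p-\frac1r$. By Lemmas \ref{range} and \ref{int}, $\n{\K(\zeta,\cdot)}_{(\theta)}\lesssim1$. For $p=1$ we conclude by Minkowski's inequality. For $p>1$ it suffices, by the weak form of Young's inequality \cite[Theorem 6.36]{Fo}, to bound $\K(\cdot,z)$ in weak $L^{1/(1-\theta)}$ uniformly in $z$.

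Fix $\theta<\theta'<\frac1{2n}$ and $w_0>0$. Apply Lemma \ref{int} to $I=\{\nu:w\le W_q(a_\nu)<2w\}$ for dyadic $w$. We use the exponent $0$ if $w\le w_0$ and the exponent $\theta'$ otherwise. As $\tau_q\lesssim W_q^\theta$, we obtain $\K(\cdot,z)\le F+F'$ with
$$\n F_{(0)}\lesssim w_0^\theta,\qquad\n{F'}_{(\theta')}\lesssim w_0^{\theta-\theta'}.$$
By Chebyshev's inequality, $\{\K(\cdot,z)>w_0^{\theta-1}\}$ has volume $\lesssim w_0$. This is the required bound.
\end{proof}

\section{Uniform estimates in $\C^2$}

In this section $\Omega\subset\C^2$ is any bounded convex domain. Differentiation is in $\zeta$, and $\delta,\tau$ are evaluated at $\zeta$. The estimates above lose a logarithm for $\alpha=0$, because $\tau$ may stay nearly constant while $\delta$ runs through many scales. We shall use a product of two weights, the first of which changes only when $\tau$ does.

Put $h(\zeta,t):=\min_{|v|=1}\n v_{\zeta,t}$. This continuous function decreases from $1/\tau$ to $0$ as $t$ goes from $0$ to $\infty$. By \eqref{norm},
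\begin{equation}\label{shift}
h(\zeta+v,t+|v|)\le h(\zeta,t).
\end{equation}
Let $\mu_\zeta$ be the positive measure $-d_th(\zeta,t)$, and set
$$E(\zeta):=\tau\int_\delta^\infty\frac{d\mu_\zeta(t)}t\le\frac1\delta.$$

\begin{lem}\label{G}
There is a form $Q''$, locally Lipschitz in $\zeta$ and holomorphic in $z$, such that $G:=1+\langle Q'',z-\zeta\rangle$ satisfies
$$|G|\lesssim(1+|\zeta-z|/\tau)^{-1/2},\qquad|\db G|+\delta\,|\db Q''|\lesssim E.$$
\end{lem}

\begin{proof}
For $j\in\mathbb Z$, let $Q_j$ and $g_j$ be given by Lemma \ref{weight} for the domain $\Omega_{2^j}$, and put $t_j:=\max(2^j,\delta)$. Then
$$|g_j|\lesssim\frac1{1+|\zeta-z|h(\zeta,2^j)},\qquad|Q_j|+|\db g_j|\lesssim t_j^{-1},\qquad|\db Q_j|\lesssim t_j^{-2}.$$
Put $\tilde h(\zeta,t):=t^{-1}\int_t^{2t}h(\zeta,t')\,dt'$. By \eqref{shift}, its local Lipschitz constant at $(\zeta,t)$ is $\lesssim\mu_\zeta([t,2t])/t$. Let $h_j:=\tilde h(\zeta,t_j)$ and $h_*:=\tilde h(\zeta,\delta)$. By \eqref{two}, $h_*\approx1/\tau$. Define
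$$Q'':=\frac1{h_*}\sum_j(h_j-h_{j+1})Q_j.$$
The coefficients are nonnegative, have sum $1$, and vanish for $2^{j+1}\le\delta$. So $G$ is the same combination of the $g_j$. Since $h_j\le h(\zeta,2^j)$,
$$|G|\lesssim\frac1{h_*}\int_0^{h_*}\frac{du}{1+|\zeta-z|u}\lesssim(1+|\zeta-z|/\tau)^{-1/2}.$$
Finally, both $|\nabla h_j|$ and $(h_j-h_{j+1})/t_j$ are $\lesssim\mu_\zeta([t_j,4t_j])/t_j$. The sum of these bounds over $2^{j+2}\ge\delta$ is $\lesssim E/\tau$, and it also dominates $|\nabla h_*|$. Leibniz's rule gives the second estimate.
\end{proof}

For the second weight we use the forms $L_\zeta$ from the proof of Lemma \ref{chain}. They equal $2\partial\varrho(\zeta)$ almost everywhere. Let $\phi\ge0$ be smooth, with integral $1$ and support in the unit ball, and put
$$\Gamma(\zeta):=\int L_{\zeta+c_0\delta v}\,\phi(v)\,dV(v),\qquad\Phi:=\langle\Gamma,z-\zeta\rangle.$$
The form $\Gamma$ is locally Lipschitz and $|\Gamma|\le1$. For a fixed vector $v$, let $m_v(\zeta)$ be the mean of $|L_{\zeta'}v|$ over the ball $|\zeta'-\zeta|<c_0\delta$. Differentiating the mollifier, we get
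\begin{equation}\label{Gam}
|\langle\Gamma,v\rangle|+\delta\,|\langle\nabla\Gamma,v\rangle|\lesssim m_v\lesssim\delta\n v_\zeta.
\end{equation}
On that ball $\re L_{\zeta'}(z-\zeta)\ge\delta(z)-2\delta$. Thus $\re\Phi\ge\delta(z)-2\delta$. Taking for $z$ a fixed point of $\Omega$, we find $c_1,\delta_0>0$ such that $|\Gamma|\ge c_1$ where $\delta<\delta_0$. Now put
$$x:=\frac\Phi{4\delta},\qquad y:=\frac1{1+x},\qquad Q':=-\frac{y\,\Gamma}{4\delta},\qquad Q:=Q''+GQ'.$$
We have $\re x\ge-\frac12$ and $g=1+\langle Q,z-\zeta\rangle=Gy$. By \eqref{four}, \eqref{Gam} and Lemma \ref G,
\begin{equation}\label{gQ}
|g|\lesssim R(\zeta,z)^{-1/2},\qquad|\nabla x|\lesssim\frac{R(\zeta,z)}\delta,\qquad|\db Q|\lesssim\frac{R(\zeta,z)}{\delta^2}.
\end{equation}
Here we used that $R(\zeta,z)\approx1$ where $\delta\ge\delta_0$. Since $R(\zeta,z)\lesssim1/\delta$, Proposition \ref{solve} applies with $M=30$. The kernel is
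$$K_0=\kappa_2\,g^Mb\wedge\db b+\kappa_1\,g^{M-1}b\wedge\db Q.$$

\begin{prop}\label{exact}
For each $z\in\Omega$ there is a locally Lipschitz $(2,0)$-form $\Xi_z$ on $\Omega$, which is $O(\delta)$ near $\partial\Omega$, such that
$$\sup_{z\in\Omega}\int_\Omega|K_0(\cdot,z)-\db\Xi_z|\,dV<\infty.$$
\end{prop}

\begin{proof}
Put $\eta:=c_1/12$. Let $\vartheta$ be a smooth function on $\C$, equal to $0$ for $|x|\le\eta/2$ and to $1$ for $|x|\ge\eta$. Define
$$\beta:=\Gamma/\Phi,\qquad\Xi_z:=\frac{\kappa_1}M\,\vartheta(x)\,g^M\,\beta\wedge b.$$
This form vanishes near $z$, and it is $O(\delta)$ near $\partial\Omega$ by \eqref{one} and \eqref{gQ}.

On the support of $\vartheta(x)$ we have $|\beta|\lesssim1/\delta$. Moreover
$$\db\beta_1=(z_2-\zeta_2)(\Gamma_2\db\Gamma_1-\Gamma_1\db\Gamma_2)/\Phi^2,$$
and similarly for $\beta_2$. So \eqref{Gam} gives $|b|\,|\db\beta|\lesssim m_e/\delta^3$ there, for every unit vector $e$. Since $Q'=(y-1)\beta$,
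$$\db Q=\db Q''+\db G\wedge Q'+G(y-1)\db\beta+G\,\db y\wedge\beta.$$
The contribution of the last term to $\vartheta(x)K_0$ is $\kappa_1\vartheta(x)G^My^{M-1}\db y\wedge\beta\wedge b$. The same term occurs in $\db\Xi_z$, and the two cancel. The remaining terms, including $(1-\vartheta(x))K_0$ and the one containing $\db\vartheta(x)$, are estimated by Lemma \ref G and \eqref{gQ}. We obtain
\begin{equation}\label{J}
|K_0-\db\Xi_z|\lesssim|\zeta-z|^{-3}+R(\zeta,z)^{(3-M)/2}(J_1+J_2+J_3+J_4),
\end{equation}
where
$$J_1:=\frac1{\delta|\zeta-z|^2},\quad J_2:=\frac E{\delta|\zeta-z|},\quad J_3:=\inf_{|e|=1}\frac{m_e}{\delta^3},\quad J_4:=\frac{\mathbf 1_{\{|x|\le\eta\}}}{\delta^2|\zeta-z|}.$$
The region $\delta\ge\delta_0$ contributes $O(1)$ to the integral. Let $A$ be one of the sets of Lemma \ref{chain}, intersected with $\{\epsilon\le\delta<\delta_0\}$. We claim that, uniformly in $\epsilon>0$,
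\begin{equation}\label{claim}
\int_AJ_i\,dV\lesssim R^3\sigma\qquad(i=1,\dots,4).
\end{equation}
The proposition follows from \eqref J and \eqref{claim}, since $\sum R^{(3-M)/2+10}\sigma$ converges when $R\ge1$ and $\sigma\lesssim1$ run over dyadic values.

Choose $a\in A$ with $\delta(a)\le2\inf_A\delta$. Use the coordinates $(s,w)$ of Lemma \ref{chain}, write $z=(s_z,w_z)$, and let $e$ be the unit vector of the $s$-axis. On $A$ we have
\begin{equation}\label{box}
|s|,|w|\le c_0\sigma,\qquad|w|+\delta(a)\le C_1R\delta.
\end{equation}
The bound $|w|\le c_0\sigma$ holds because $A$ has diameter at most $c_0\sigma$ by construction.

\smallskip
\noindent{\bf Estimate of $J_1$.} By \eqref{box}, $J_1\lesssim R|w|^{-1}|w-w_z|^{-1/2}|s-s_z|^{-3/2}$. The integral of this over the box is $\lesssim R\sigma$.

\smallskip
\noindent{\bf Estimate of $J_2$.} Fix $s$ and $\varphi$. Put $\zeta_0:=(s,0)$ and $H(t):=h(\zeta_0,t)$, so that $H(0)\lesssim1/\sigma$ by Lemma \ref{chain}(i). Let the ray $\zeta=(s,re^{i\varphi})$ leave $\Omega$ at $r=r_1$. By convexity of $\Omega_t$, $(1-r/r_1)h(\zeta,t)\le H(t)$. For $\zeta\in A$ and $t\ge\delta$, this and \eqref{shift} give
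$$h(\zeta,t)\le H(t)+\frac r{r_1\sigma},\qquad h(\zeta,2t)\ge H(2t+r)\ge H(C_2Rt).$$
We divide the difference by $t$ and sum over $t=2^j\delta$, $j\ge0$. As $\delta\ge r/(C_1R)$, we obtain
$$E(\zeta)\lesssim\sigma R\int_{r/(C_1R)}^\infty\frac{d\mu_{\zeta_0}(t)}t+\frac R{r_1}.$$
By Fubini's theorem, the integral of the right side over $0<r<r_1$ is $\lesssim\sigma R^2H(0)+R\lesssim R^2$. Now $J_2\lesssim RE/(r|s-s_z|)$. Polar coordinates in $w$, followed by integration in $s$, give \eqref{claim}.

\smallskip
\noindent{\bf Estimate of $J_3$.} We prove \eqref{claim} for $m_e/\delta^3$. For $|s|\le10c_0\sigma$, the function $\varrho$ is positive at $(2s,0)$ and at $(-s,0)$. By concavity,
$$\tfrac12\varrho(0,2w)\le\varrho(s,w)\le2\varrho(0,w/2).$$
Let $\Delta(w)\ge0$ be the difference of the two outer terms. Concavity in $s$ now gives $|\partial_s\varrho|\lesssim\Delta(w)/\sigma$ for $|s|\le3c_0\sigma$. The balls defining $m_e$ lie in this region, because $\delta<2\sigma$. So by \eqref{box} and Fubini's theorem,
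$$\int_A\frac{m_e}{\delta^3}\,dV\lesssim R^3\sigma\int_\C\frac{\Delta(w)\,dV(w)}{(|w|+\delta(a))^3}.$$
For $|w|\le\delta(a)$ we have $\Delta\lesssim\delta(a)$, and this part of the last integral is $O(1)$. For $w=re^{i\varphi}$, put $\psi(r):=\varrho(0,re^{i\varphi})/r$. Then $\Delta(w)=r(\psi(r/2)-\psi(2r))$, and $|\psi(r)|\le3$ for $r\ge\delta(a)/2$. Hence the integral
$$\int_{\delta(a)}^\infty\frac{\Delta(re^{i\varphi})}{r^2}\,dr=\int_{\delta(a)}^\infty\big(\psi(r/2)-\psi(2r)\big)\frac{dr}r$$
telescopes and is at most $6\log4$. This proves \eqref{claim}.

\smallskip
\noindent{\bf Estimate of $J_4$.} Write $\Phi=\Gamma_1(s_z-s)+\Gamma_2(w_z-w)$. Where $|\Gamma_1||\zeta-z|\ge\eta\delta$, we have $J_4\lesssim m_e/\delta^3$, which has just been treated. At the other points of $A$ with $|x|\le\eta$,
$$c_1|w-w_z|\le(|\Gamma_1|+|\Gamma_2|)|w-w_z|\le6\eta\delta.$$
So $|w-w_z|\le\delta/2$, and therefore $\delta\approx\varrho(s,w_z)$. For fixed $s$, the integral of $\delta^{-2}$ over these $w$ is thus $O(1)$. Integrating $|s-s_z|^{-1}$ gives $O(\sigma)$. The proof of \eqref{claim} is complete.
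\end{proof}

\section{Lower bounds for solutions}

\begin{prop}\label{nec}
The conditions of Theorem \ref B are necessary on every bounded convex domain.
\end{prop}

\begin{proof}
Fix $a\in\Omega$ and take adapted coordinates $w=(w',w'')\in\C^q\times\C^{n-q}$ centered at $a$. The radii below are evaluated at $a$. With $g_a$ as in \eqref{ga}, put
$$F(w):=g_a(a,a+w)^{2n+2}\,w_n/\delta,\qquad f:=F\,\chi(w'/\tau_q)\,d\bar w_1\wedge\dots\wedge d\bar w_q,$$
where $\chi\in\mathcal C_0^\infty(\C^q)$ equals $1$ on the unit polydisc. The function $F$ is holomorphic on $\Omega$ and $|F|\lesssim(1+\n w_a)^{-2n-1}$. So $f$ is closed and $\n f_{L^p}\lesssim W_q^{1/p}$.

Let $v:=(0,\dots,0,c\delta)$ and $F_1(w):=F(w+v)-F(w)$. For $c$ small, Cauchy's estimates give $|F_1(0)|\ge c/2$. They then give $|F_1|\ge c/4$ on a polydisc $\Pi$ with radii $c'\min(\tau_j,\tau_q)$. Here $c,c'$ depend only on $n$, and $\Pi$ has volume $\approx W_q$.

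Suppose $\db u=f$, and put $u_1(w):=u(w+v)-u(w)$. Since $q<n$, we have $\db u_1=F_1\,d\bar w_1\wedge\dots\wedge d\bar w_q$ on $\Pi$. Test this equation against
$$\psi F_1^{-1}\,dw_1\wedge\dots\wedge dw_n\wedge d\bar w_{q+1}\wedge\dots\wedge d\bar w_n,$$
where $\psi$ is a fixed nonnegative bump function rescaled to $\Pi$. Only derivatives of $\psi$ in $\bar w'$ occur, so $\tau_qW_q\lesssim\int_\Pi|u_1|\,dV$. Therefore
$$\tau_q\lesssim\delta^\alpha\n u_{\Lambda_\alpha}\qquad\text{and}\qquad\tau_q\lesssim W_q^{-1/r}\n u_{L^r}.$$
If the equation is solvable, we can choose $u$ of norm $\lesssim W_q^{1/p}$. This gives the two conditions.
\end{proof}

For $n\ge3$ there is a further obstruction, which the radii $\tau_j$ do not detect. In the rest of the paper $z'=x+iy\in\C^{n-1}$.

\begin{lem}\label{cone}
Let $n\ge3$ and $0<\beta<\frac{n-2}4$. For every large $\lambda$ there is a smooth closed $(0,1)$-form $f$ on $\C^{n-1}$, with $|f|\le e^{\lambda|x|}$, such that every solution of $\db u=f$ on $\{|z'|<3\}$ satisfies $\sup|u|e^{-\lambda|x|}\ge\lambda^\beta$.
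\end{lem}

\begin{proof}
Put $\mu:=\lambda^\eta$, with $\eta>0$ small. Take a maximal $\sqrt{\mu/\lambda}$-separated set of unit vectors $\omega\in\R^{n-1}$. It has $S\approx(\lambda/\mu)^{(n-2)/2}$ elements. Define
$$H(z'):=\sum_\omega e^{(\lambda+\mu)\,\omega\bullet z'},\qquad u_0:=\chi(\mu x)H,$$
where $\chi$ is smooth, equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$. We have
$$(\lambda+\mu)\,\omega\bullet x-\lambda|x|\le\mu|x|-\tfrac\lambda2|x|\,\big|\omega-x/|x|\big|^2.$$
Hence $|u_0|\lesssim Se^{\lambda|x|}$. By the separation of the $\omega$, also $|H|\lesssim e^{\lambda|x|}$ for $1\le\mu|x|\le2$. Thus $|\db u_0|\lesssim\mu e^{\lambda|x|}$.

Suppose that $\db u=\db u_0$ and $|u|\le Be^{\lambda|x|}$ on $\{|z'|<3\}$. We claim that $B\gtrsim\sqrt S$, and we may assume $B\le S$. The function $F:=u_0-u$ is holomorphic and $|F|\lesssim Se^{\lambda|x|}$. Fix $\psi\ge0$ in $\mathcal C_0^\infty(\{|y|<1\})$ with integral $1$.

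Fix $\omega$ and a real vector $y'\perp\omega$ with $|y'|<1$. The holomorphic function $t\mapsto F(t\omega+iy')e^{-\lambda t}$ is $O(S)$ on the rectangle $0\le\re t\le1$, $|\operatorname{Im}t|\le1$. For any $j$, extend the function $i\xi\mapsto\psi(\xi\omega+y')$ from the imaginary axis to a function $\tilde\psi$ on this rectangle. We require that $\tilde\psi$ vanish near the other three sides and that $\db\tilde\psi=O((\re t)^j)$. Stokes' theorem, applied to $F(t\omega+iy')e^{-(\lambda+\mu)t}\tilde\psi\,dt$, and integration in $y'$ give
$$\int F(iy)\,e^{-i(\lambda+\mu)\omega\bullet y}\,\psi(y)\,dy=O(S\mu^{-j}).$$
Taking $j$ large and summing over $\omega$, we find $\int F\overline H\psi\,dy=o(1)$ on $x=0$, as $\lambda\to\infty$. The frequencies of $H(iy)$ are $\sqrt\lambda$-separated and $\widehat\psi$ decreases rapidly, so $\int|H|^2\psi\,dy=S+o(1)$. Since $u=H-F$ on $x=0$, the Cauchy--Schwarz inequality gives
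$$S+o(1)=\Big|\int u\overline H\psi\,dy\Big|\le B\,(S+o(1))^{1/2}.$$
This proves the claim. Take $f:=c\mu^{-1}\db u_0$, and choose $\eta$ so small that $\mu^{-1}\sqrt S/\lambda^\beta\to\infty$.
\end{proof}

We pass from weights to Hartogs domains by the device of Sibony \cite{Si} and Berndtsson \cite{Be}, also used in \cite{Du}. In the next lemma, $\Lambda_0$ stands for $L^\infty$.

\begin{lem}\label{hart}
Let $D=\{|z_n|^2+\Psi(z')<1\}$ be bounded, with $\Psi\ge0$ convex. Let $\beta$ be as in Lemma \ref{cone}, and let $0\le\alpha<1$. Suppose there are triples $(k,r,\lambda)$, with $k\in\mathbb N$, $r>0$, $k\ge\lambda^2$ and $\lambda\to\infty$, such that $k^\alpha r\lambda^\beta\to\infty$ and
$$k\Psi(rz')\ge2\lambda|x|-C\ \text{ on }\C^{n-1},\qquad k\Psi(rz')\le2\lambda|x|+C\ \text{ for }|z'|<3.$$
Then some closed $(0,1)$-form, continuous on $\overline D$, has no solution in $\Lambda_\alpha(D)$.
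\end{lem}

\begin{proof}
Write $D=\{|z_n|<e^{-\phi(z')}\}$, where $\phi:=-\frac12\log(1-\Psi)$. Then $k\phi(rz')\ge\lambda|x|-C$ wherever $\phi$ is defined. For $|z'|<3$ we have $\Psi(rz')=O(\lambda/k)$, so $k\phi(rz')=\lambda|x|+O(1)$.

With $f=\sum f_jd\bar z_j$ from Lemma \ref{cone}, the smooth closed forms $z_n^k\sum f_j(z'/r)\,d\bar z_j$ are uniformly bounded on $D$. A solution $U$ for such a form is holomorphic in $z_n$. If $U_k(z')$ is its $k$th Taylor coefficient, then $u(z'):=U_k(rz')/r$ solves $\db u=f$ on $\{|z'|<3\}$. Cauchy's formula, applied to $U(z',z_n)-U(z',e^{i\pi/k}z_n)$, gives $|U_k|\lesssim k^{-\alpha}e^{k\phi}\n U_{\Lambda_\alpha}$. Hence $\n U_{\Lambda_\alpha}\gtrsim k^\alpha r\lambda^\beta\to\infty$. The open mapping theorem, applied to the Banach space of closed forms continuous on $\overline D$, finishes the proof.
\end{proof}

\section{Proof of the main results}

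\noindent{\bf Proof of Theorem \ref B.} Combine Propositions \ref{solve}, \ref{suff} and \ref{nec}.\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref A.}
Let $\rho$ be the sum in (1.1), and fix $\xi\in\partial\Omega_N$ and $v\in\C^n$. Write $A_j:=\xi_j\bullet\xi_j=|A_j|\omega_j$ with $|\omega_j|=1$, and put
$$B_j:=2\,\xi_j\bullet v_j,\qquad L(v):=2\,\bar\xi\bullet v+\sum_j\bar\omega_jB_j.$$
Then
$$\rho(\xi+\lambda v)-1=\re(\lambda L(v))+\sum_jE_j(\lambda B_j)+O(|\lambda v|^2),$$
where $E_j(w):=|A_j+w|-|A_j|-\re(\bar\omega_jw)\ge0$. An elementary computation gives $\max_{|w|\le s}E_j(w)\approx s^2/(|A_j|+s)$. Also, the mean of $\rho(\xi+\lambda v)-1$ over $|\lambda|=r$ is at least $r^2|v|^2$. It follows that
$$\max_{|\lambda|\le r}\rho(\xi+\lambda v)-1\approx r^2|v|^2+r|L(v)|+\sum_j\frac{r^2|B_j|^2}{|A_j|+r|B_j|}.$$
For $t\le1$, the $t$-neighborhood of $\Omega_N$ lies between two sets $\{\rho<1+ct\}$ and $\{\rho<1+Ct\}$. Therefore, uniformly in $\xi$,
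\begin{equation}\label{N}
\n v_{\xi,t}\approx\frac{|v|}{\sqrt t}+\frac{|L(v)|}t+\sum_j\frac{|\xi_j\bullet v_j|}{t+\sqrt{t|A_j|}}.
\end{equation}
In particular \eqref U holds with $\varepsilon=\frac12$.

Let $z\in\Omega_N$, let $t:=\delta(z)$, and let $\xi$ be a nearest boundary point, so that $\n\cdot_z\approx\n\cdot_{\xi,t}$. The terms of \eqref N with $n_j=1$ are at most $|v|/\sqrt t$. Thus $\n v_z\approx|v|/\sqrt t$ on a subspace of codimension at most $k+1$. So $t\le\tau_j\lesssim\sqrt t$ for all $j$, and $\tau_j\approx\sqrt t$ for $j\le n-k-1$. This gives
$$W_q\gtrsim(\tau_q/\sqrt t)^{2q}\,t^{\,n+\min(k+1,\,n-q)}=(\tau_q/\sqrt t)^{2q}\,t^d.$$
Hence $\gamma_\theta\lesssim\delta^{1/2-d\theta}$ for $0\le\theta\le\frac1{2d}$, and the estimates follow from Proposition \ref{suff}.

For the sharpness, let $\mathcal S$ be a set of $\min(k,n-q-1)$ indices with $n_j\ge2$. Choose $\xi\in\partial\Omega_N$ with all $\xi_j\ne0$, and with $A_j=0$ exactly for $j\in\mathcal S$. The forms $\xi_j\bullet v_j$, $j\in\mathcal S$, are linearly independent and vanish at $v=\xi$, whereas $L(\xi)=2$. By \eqref N, at the point $z=(1-t)\xi$, exactly $\#\mathcal S+1\le n-q$ of the radii are $\approx t$ as $t\to0$, and the others are $\approx\sqrt t$. So $\gamma_\theta(z)\approx\delta(z)^{1/2-d\theta}$ for every $\theta$, and Proposition \ref{nec} applies.\hfill$\square$

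\medskip
\noindent{\bf Proof of Theorem \ref C.}
Let $T$ be the solution operator with the kernel $K_0$ of Section 6, and let $f$ be bounded and closed. With the cut-off functions of Proposition \ref{solve}, we have $\int f\wedge\db(\psi_\epsilon\Xi_z)=0$. Since $\Xi_z=O(\delta)$ and $\db\Xi_z\in L^1$, letting $\epsilon\to0$ gives $\int f\wedge\db\Xi_z=0$. Thus
$$Tf(z)=\pm\int_\Omega f\wedge(K_0-\db\Xi_z),$$
and Proposition \ref{exact} yields the estimate.\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref D.}
(i) The function $\rho:=|z|^2+|x|$ satisfies $\rho(z+v)+\rho(z-v)\ge2\rho(z)+2|v|^2$. Hence $\tau_1^2\le1-\rho\lesssim\delta$. Apply Lemma \ref{hart} with $\Psi=|z'|^2+|x|$, $r=k^{-1/2}$ and $\lambda=\sqrt k/2$. Then $k\Psi(rz')=2\lambda|x|+|z'|^2$ and $k^\alpha r\lambda^\beta\approx k^{\alpha-1/2+\beta/2}$. If $\alpha\ge0$ and $\alpha>\frac{6-n}8$, this tends to infinity for $\beta$ close to $\frac{n-2}4$.

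(ii) Fix a smooth function $\vartheta$ on $[0,\infty)$ such that $\vartheta=0$ on $[0,3]$, $\vartheta''>0$ on $(3,\infty)$, and $t-C\le\vartheta(t)\le t$. Put $r_1:=\frac12$, $\lambda_j:=r_j^{-8}$, $r_{j+1}:=r_j/\lambda_j$, and
$$\Psi_j(z'):=\vartheta(|x|/r_{j+1})+\lambda_j^{-1}\vartheta(|z'|/r_{j+1}).$$
The function $\Psi_j$ is smooth, convex and nonnegative. It vanishes for $|z'|\le3r_{j+1}$, has positive definite Hessian elsewhere, and tends to infinity with $|z'|$. Choose increasing integers $k_j\ge\lambda_j^2$ such that the $\mathcal C^j$ norm of $\Psi_j/k_j$ on $\{|z'|\le j+3\}$ is at most $2^{-j}/k_{j-1}$, where $k_0:=1$. Then $\Psi:=2\sum_j\Psi_j/k_j$ is smooth and convex, $\Psi(0)=0$, and its Hessian is positive definite for $z'\ne0$. So $D:=\{|z_n|^2+\Psi(z')<1\}$ is a smooth bounded convex domain, strongly convex outside the circle $\{z'=0,\ |z_n|=1\}$.

For all $z'$ we have
$$k_j\Psi(r_jz')\ge2\vartheta(\lambda_j|x|)\ge2\lambda_j|x|-2C.$$
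For $|z'|<3$, the terms of $k_j\Psi(r_jz')$ of index less than $j$ vanish. The term of index $j$ is at most $2\lambda_j|x|+6$, and the later terms add up to at most $2$. Finally $r_j\lambda_j^{1/5}=r_j^{-3/5}\to\infty$. Lemma \ref{hart} applies with $\alpha=0$ and $\beta=\frac15$.\hfill$\square$

\medskip
We end with two remarks and an open problem.

1. The exponent for $N=(2,2)$ can be checked by hand. After a unitary change of variables the domain is
$$\{(|a_1|+|a_2|)^2+(|b_1|+|b_2|)^2<1\}.$$
Put $s=(a_1+b_1)/\sqrt2$, $t=(a_1-b_1)/\sqrt2$ and $f=(1-s)^{-\kappa}d\bar t$, with $0<\kappa<\frac12$. Near $(s,t)=(1,0)$, the fiber over $(s,t)$ has volume $\approx(1-|s|^2-|t|^2)^4$. So $f\in L^p$ whenever $\kappa<7/p$. The slice $a_2=b_2=0$ is the unit ball, on which Cauchy's formula in $t$ shows that no solution is better than $\Lambda_{1/2-\kappa}$. Thus $\frac12-\frac6p$ is not attained.

2. The first estimate of Lemma \ref{int} does not use Lemma \ref{sum}. Hence the case $p=1$ of Theorem \ref B(ii), and solvability from $L^1$ to $L^1$, hold on every bounded convex domain of $\C^n$.

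3. For $n\ge3$ and domains which are not of uniform finite type, we have no necessary and sufficient condition. By Theorem \ref D, the conditions of Theorem \ref B do not suffice. What should replace them?

\end{document}
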